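\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremintro}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\N{\mathbb{N}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\Hs{\mathcal{H}}
\def\ve{\varepsilon}
\def\G{\Gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\intc}{\operatorname{Int}}

\begin{document}

\title[Optimal boundary behavior]{Optimal boundary behavior of compact complete minimal immersions in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53A10; Secondary 53C42, 28A78, 30B10}
\keywords{Complete minimal surfaces, modulus of continuity, Hausdorff measure}

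\begin{abstract}
Let $M$ be a domain obtained by removing finitely or countably many disjoint smooth closed disks from a compact Riemann surface. We prove that $M$ admits a complete conformal minimal immersion in $\R^3$ with modulus of continuity $\omega$ if and only if $\int_0\omega(t)\,t^{-1}(\log\frac1t)^{-1/2}dt=\infty$. In that case the boundary can be made to consist of disjoint Jordan curves which are null for any given Hausdorff gauge $h$ with $\liminf_{t\to0}h(t)/t=0$.

This condition on $h$ is sharp as well: the limit set of an isolated end of a complete minimal surface, if nonempty, never has $\sigma$-finite length.
\end{abstract}

\maketitle

\section{Introduction}

Nadirashvili \cite{N} discovered in 1996 that a ball of $\R^3$ contains complete immersed minimal disks. It is now known that complete bounded minimal surfaces can have any topology \cite{FMM}. This paper concerns the examples which are best behaved at the boundary, in the sense of the following definition from \cite{A}.

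\begin{definition}
A minimal immersion $X:M\to\R^3$ of a domain $M$ in a compact Riemann surface is compact if it has a continuous extension to $\overline M$.
\end{definition}

Mart\'in and Nadirashvili \cite{MN} found compact complete minimal disks bounded by Jordan curves of Hausdorff dimension $1$. Alarc\'on \cite{A} obtained examples of every finite topological type, with embedded boundary of dimension $1$, and showed that they are dense among the solutions of the Plateau problem. His method controls neither the conformal structure of $M$ nor the topology of $\partial M$. Both were controlled by Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL}. The strongest result in this line is due to Alarc\'on and Forstneri\v c \cite{AF3}: every domain of the following kind carries a compact complete conformal minimal immersion bounded by disjoint Jordan curves of dimension $1$.

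\begin{definition}\label{def:domain}
A domain with disk ends is a connected open set $M=M'\setminus\bigcup_iD_i$, where $M'$ is a compact Riemann surface and $D_1,D_2,\ldots$ is a nonempty finite or countable family of pairwise disjoint closed disks with $C^\infty$ boundaries.
\end{definition}

See also \cite{Fo} for Cantor sets of ends and \cite{AF4} for surfaces with symmetries. To our knowledge, no modulus of continuity has been obtained for any of these immersions. As for the size of the boundary curves, they are known to be nowhere rectifiable \cite{ADFL,AF3}, which leaves open whether their length can be $\sigma$-finite. We determine exactly how regular the immersion, and how small its boundary, can be.

\begin{theoremintro}
Let $M$ be a domain with disk ends and $\omega$ a concave modulus of continuity. There is a complete conformal minimal immersion $X:M\to\R^3$ with $|X(p)-X(q)|\le\mathrm{const}\cdot\omega(\dist(p,q))$ if and only if
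\begin{equation}\label{eq:div}
\int_0^{1/2}\frac{\omega(t)}{t\sqrt{\log(1/t)}}\,dt=\infty .
\end{equation}
If \eqref{eq:div} holds and $h$ is a gauge with $\liminf_{t\to0}h(t)/t=0$, then $X$ can be chosen so that $X_{|\partial M}$ is an embedding, $X(\partial M)$ has Hausdorff dimension $1$, and $\Hs^h(X(\partial M))=0$.
\end{theoremintro}

For instance, the modulus $(\log\frac1t)^{-a}$ occurs precisely when $a\le1/2$. The density statements of \cite{A,ADFL} hold for these immersions too, and in the H\"older-type norm defined by $\omega$ (Theorem \ref{th:exist}). Our second result shows that the hypothesis on $h$ cannot be relaxed. It assumes neither boundedness, nor continuity up to the boundary, nor finite genus.

\begin{theoremintro}
Let $\G$ be the limit set of an isolated end of a complete minimal surface immersed in $\R^n$. Then no nonempty relatively open subset of $\G$ has $\sigma$-finite length.
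\end{theoremintro}

Every open surface with at most countably many ends has an isolated end. We have not been able to decide whether a complete bounded minimal surface without isolated ends can have a limit set of $\sigma$-finite length.

The earlier constructions choose each deformation at a scale much finer than the previous one, with no bound on the ratio. To reach \eqref{eq:div} the scales must form a geometric progression, and then consecutive deformations interact. We keep Nadirashvili's principle of pushing orthogonally to the accumulated displacement, and we use high frequency perturbations of the spinor data as in \cite{AF2,ADFL}. The new ingredient is an explicit choice of the directions, by a recursion of Rudin--Shapiro type \cite{Ru}, for which the displacements and their interactions telescope. Lacunary series were used by Jones \cite{J} for the related problem on complex curves. Periods are corrected as in \cite{AF1}, and the final limit, including the covering estimate for the boundary, follows \cite{MN,A,AF3}. The necessity of \eqref{eq:div} is a classical kind of Littlewood--Paley estimate. The second theorem uses Hildebrandt's quadratic cone barriers \cite{H}, together with a version for continua of a theorem of Cs\"ornyei and Wilson \cite{CW} on tangents of simple curves of $\sigma$-finite length.

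\section{Preliminaries}

\subsection{Riemann surfaces background}

We fix a Riemannian distance $\dist$ on $M'$. For $M$ as in Definition \ref{def:domain}, put $N_j=M'\setminus\bigcup_{i\le j}\intc D_i$. These are compact bordered Riemann surfaces, and they are eventually constant if there are finitely many disks. Recall Sierpi\'nski's theorem that a continuum has no nontrivial countable partition into closed sets. It gives $\overline M=\bigcap_jN_j$ and $\partial M=\bigcup_i\partial D_i$, and shows that the $D_i$ are the components of the compact set $M'\setminus M$. The space of these components is countable, compact and Hausdorff, so it has an isolated point. Thus some $D_i$ has a neighborhood which meets no other disk.

A \emph{modulus of continuity} is a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. Then $\omega(t)/t$ is nonincreasing. For a map $f$ on a compact metric space $A$ we write
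\[
\|f\|_{\omega,A}=\sup_A|f|+\sup_{p\ne q}\frac{|f(p)-f(q)|}{\omega(\dist(p,q))}.
\]
This norm is dominated by the Lipschitz norm. A bi-Lipschitz change of the distance replaces it by an equivalent norm.

\subsection{Minimal surfaces background}

For $\xi=(u,v)$ and $\eta=(a,b)$ in $\C^2$ set
\[
\beta(\xi,\eta)=\big(ua-vb,\ {\rm i}(ua+vb),\ ub+va\big),\qquad\beta(\xi)=\beta(\xi,\xi).
\]
The map $\beta$ is symmetric and bilinear, and $|\beta(\xi,\eta)|\le\sqrt2|\xi||\eta|$. A conformal minimal immersion $X$ of an open Riemann surface in $\R^3$ satisfies
\begin{equation}\label{eq:spin}
dX=\re\big(\beta(s)\,\theta\big),\qquad ds_X=|s|^2|\theta|,
\end{equation}
where $\theta$ is a holomorphic $1$-form and $s$ a holomorphic map to $\C^2$, both without zeros. To see this, write the Gauss map as a quotient of two holomorphic functions without common zeros. Conversely, such a pair $(s,\theta)$ defines a conformal minimal immersion if $\beta(s)\theta$ has imaginary periods. These periods give the flux. The immersion is nonflat if and only if the values of $s$ span $\C^2$. We write $\dist_X$ for the intrinsic distance.

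Put $J(u,v)=(-\bar v,\bar u)$ and $\nu(\xi)=\beta(\xi,J\xi)$. One checks that $\nu(\xi)\in\R^3$, $|\nu(\xi)|=|\xi|^2$ and $\beta(J\xi)=-\overline{\beta(\xi)}$. Since $J(\xi+\bar cJ\xi)=J\xi-c\xi$ for $c\in\C$, we get
\begin{equation}\label{eq:hopf}
\begin{aligned}
|\xi+\bar cJ\xi|^2&=(1+|c|^2)|\xi|^2,\\
\nu(\xi+\bar cJ\xi)&=(1-|c|^2)\nu(\xi)-2\re\big(c\,\beta(\xi)\big).
\end{aligned}
\end{equation}

We shall use three known facts. In the first two, $N$ is a smoothly bounded compact domain in an open Riemann surface and $X:N\to\R^3$ is a conformal minimal immersion of class $C^1$.
\begin{enumerate}[\rm(F1)]
\item $X$ is a $C^1(N)$-limit of nonflat conformal minimal immersions defined on neighborhoods of $N$ and having the same flux \cite[Theorem 3.6.1]{AFL}.
\item $X$ is a $C^1(N)$-limit of conformal minimal immersions which are injective on $\partial N$ and have the same flux \cite[Theorem 4.5]{ADFL}.
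\item In a complete minimal surface in $\R^n$, an intrinsic ball of radius $r$ has area at least $\pi r^2$. (Integrating $\Delta|X-X(p)|^2=4$ over the ball centered at $p$ gives $4A(r)\le2rA'(r)$ for its area.)
\end{enumerate}

\subsection{Hausdorff measures}

A \emph{gauge} is a nondecreasing function $h$ with $h(0)=0$ and $h(t)>0$ for $t>0$. We denote by $\Hs^h$ the Hausdorff measure obtained from the sums $\sum h(\operatorname{diam}U_j)$. \emph{Length} means $\Hs^1$, the case $h(t)=t$. Open Euclidean balls are written $\B(x,r)$.

\subsection{Preliminary lemmas}

Fix $\kappa\in\{0,1\}$. Let $\|\cdot\|$ be the maximum norm on $\T=\partial\D$. For a vector valued polynomial $G$ with $G(0)=0$ put
\[
I[G](z)=\int_0^zG(\zeta)\,\zeta^{\kappa-1}d\zeta .
\]
Then $I[G]$ is $\|G\|$-Lipschitz on $\overline\D$. If $G$ vanishes at $0$ to order at least $m$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
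|G(z)|\le\|G\|\,|z|^m\ \text{ on }\overline\D,\qquad\|I[G]\|\le\|G\|/m .
\end{equation}
We set
\[
\Lambda=10^4,\qquad n_k=\Lambda^k,\qquad A_k=\{e^{-2/n_k}\le|z|\le e^{-1/n_k}\}.
\]
The annuli $A_k$ are pairwise disjoint. In this subsection $C$ denotes absolute constants.

The first lemma gives a (possibly branched) minimal disk of intrinsic radius at least of order $K$ and extrinsic radius $O(\sqrt K)$, using only $K$ consecutive scales.

\begin{lemma}\label{lem:block}
For every $K\in\N$ there are polynomial maps $t_k:\C\to\C^2$, $K<k\le2K$, which together with $\sigma=\sum_kt_k$ satisfy
\begin{enumerate}[\rm({L1}.1)]
\item $t_k$ vanishes at $0$ to order at least $n_k/2$, and $\|t_k\|\le2\sqrt{n_k}$.
\item $|\re I[\beta(\sigma)]|\le C\sqrt K$ on $\overline\D$.
\item $|\sigma|\ge\sqrt{n_k}/30$ on $A_k$, for $K<k\le2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ve=1/(2\sqrt K)$ and $f_K=0$. For $K<k\le2K$ define
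\[
f_k=f_{k-1}+\sqrt{n_k}\,z^{n_k},\qquad g_k=f_k^2-f_{k-1}^2,\qquad h_k=I[g_k].
\]
The polynomial $g_k=\sqrt{n_k}z^{n_k}(f_k+f_{k-1})$ has its exponents in $[n_k,2n_k]$, and $\|g_k\|\le2n_k$. Hence $\|h_k\|\le2$. On $\T$ define
\[
\xi_K=(1,0),\qquad\xi_k=\xi_{k-1}+\ve\,\overline{h_k}\,J\xi_{k-1}.
\]
By induction, $\xi_k$ is the restriction of a Laurent polynomial with exponents in $[-4n_k,4n_k]$, which we also call $\xi_k$. Since $\ve^2|h_k|^2\le1/K$, \eqref{eq:hopf} shows that on $\T$
\begin{equation}\label{eq:xi}
1\le|\xi_k|^2\le e,\qquad|\xi_k-\xi_{k-1}|\le4\ve,\qquad|\xi_k'|\le20\,\ve n_k .
\end{equation}
For the last bound, apply Bernstein's inequality to each $\xi_j-\xi_{j-1}$ and add. Now set
\[
t_k=\sqrt{n_k}\,z^{n_k}\xi_{k-1},\qquad\sigma_K=0,\qquad\sigma_k=\sigma_{k-1}+t_k .
\]
Property (L1.1) is clear.

To prove (L1.2), consider
\[
E_k=\beta(\sigma_k)-\beta(\sigma_{k-1})-z^{1-\kappa}\big(h_k\,\beta(\xi_{k-1})\big)' .
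\]
We have $\beta(\sigma_k)-\beta(\sigma_{k-1})=\beta(t_k,\sigma_k+\sigma_{k-1})$ and
\[
z^{1-\kappa}h_k'\,\beta(\xi_{k-1})=g_k\,\beta(\xi_{k-1})=\beta\big(t_k,(f_k+f_{k-1})\xi_{k-1}\big).
\]
Moreover $\sigma_k-f_k\xi_{k-1}=\sigma_{k-1}-f_{k-1}\xi_{k-1}$. Therefore
\[
E_k=2\beta(t_k,\sigma_{k-1}-f_{k-1}\xi_{k-1})-2z^{1-\kappa}h_k\,\beta(\xi_{k-1},\xi_{k-1}').
\]
By \eqref{eq:xi},
\[
\|\sigma_{k-1}-f_{k-1}\xi_{k-1}\|\le\sum_{K<j<k}\sqrt{n_j}\,\|\xi_{j-1}-\xi_{k-1}\|\le\sum_{j<k}4\ve(k-j)\sqrt{n_j}\le C\ve\sqrt{n_k},
\]
so $\|E_k\|\le C\ve n_k$. Both $E_k$ and $h_k\beta(\xi_{k-1})$ are polynomials vanishing at $0$ to order at least $n_k-8n_{k-1}\ge n_k/2$. Thus $\|I[E_k]\|\le C\ve$, and summing over $k$ gives
\begin{equation}\label{eq:err}
\Big\|I[\beta(\sigma)]-\sum_kh_k\,\beta(\xi_{k-1})\Big\|\le CK\ve\le C\sqrt K .
\end{equation}
On the other hand, \eqref{eq:hopf} with $c=\ve h_k$ yields on $\T$
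\[
2\ve\sum_k\re\big(h_k\,\beta(\xi_{k-1})\big)=\nu(\xi_K)-\nu(\xi_{2K})-\sum_k\ve^2|h_k|^2\nu(\xi_{k-1}).
\]
The right side has norm at most $3e$. Together with \eqref{eq:err} this gives (L1.2) on $\T$, and the maximum principle gives it on $\overline\D$.

Finally, let $z\in A_k$. The maximum principle for the polynomial $z^{4n_{k-1}+1}\xi_{k-1}'$ gives $|\zeta\xi_{k-1}'(\zeta)|\le20\ve n_{k-1}e^{8/\Lambda}$ for $|z|\le|\zeta|\le1$. Integrating along the radius,
\[
|\xi_{k-1}(z)-\xi_{k-1}(z/|z|)|\le40\ve e^{8/\Lambda}/\Lambda<1/2 .
\]
Hence $|t_k(z)|\ge\sqrt{n_k}/(2e^2)\ge\sqrt{n_k}/15$. By (L1.1) and \eqref{eq:schwarz},
\[
\sum_{j\ne k}|t_j(z)|\le2\sqrt{n_k}\sum_{i\ge1}\big(\Lambda^{-i/2}+\Lambda^{i/2}e^{-\Lambda^i/2}\big)\le\frac{\sqrt{n_k}}{30}.
\]
This proves (L1.3).
\end{proof}

We now add such blocks, with weights adapted to $\omega$.

\begin{lemma}\label{lem:model}
Assume \eqref{eq:div}. There are polynomial maps $\tau_\mu:\C\to\C^2$ with $\tau_\mu(0)=0$ and finite sets $\mathcal K_\mu\subset\N$ such that, as $\mu\to\infty$,
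\begin{enumerate}[\rm({L2}.1)]
\item $\min\mathcal K_\mu\to\infty$, and $\tau_\mu\to0$ locally uniformly in $\D$.
\item $F_\mu=\re I[\beta(\tau_\mu)]$ and $S_\mu=I[\tau_\mu]$ tend to $0$ in the norm $\|\cdot\|_{\omega,\overline\D}$.
\item The numbers $\ell_{\mu,k}=\min_{A_k}|\tau_\mu|$ satisfy
\[
\min_{k\in\mathcal K_\mu}\ell_{\mu,k}\to\infty,\qquad\sum_{k\in\mathcal K_\mu}\ell_{\mu,k}^2/n_k\to\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to obtain all this with $\|F_\mu\|_{\omega,\overline\D}$ merely bounded. Indeed, we can then multiply $\tau_\mu$ by positive numbers tending to $0$ slowly enough. We may assume $\omega(1)\le1$. Put
\[
K_m=4^m,\qquad r_m=\Lambda^{-2K_m},\qquad b_m=\omega(r_m)-\omega(r_{m+1}).
\]
The integral in \eqref{eq:div} over $[r_{m+1},r_m]$ is at most $C2^m\omega(r_m)$, and
\[
\sum_m2^m\omega(r_m)=\sum_m2^m\sum_{l\ge m}b_l\le2\sum_l2^lb_l .
\]
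So $\sum2^mb_m=\infty$. The series still diverges over the set $\mathcal M=\{m:b_m\ge1/K_m\}$. We claim that
\begin{equation}\label{eq:mod}
\sum_{m\in\mathcal M}b_m\min\{1,t/r_m\}\le4\,\omega(t),\qquad t>0 .
\end{equation}
The terms with $r_m\le t$ add up to at most $\omega(t)$, by telescoping. If there are other terms, let $m$ be the largest element of $\mathcal M$ with $r_m>t$. Then $\sum_{l<m}b_l/r_l\le2\Lambda^{K_m/2}\le2b_m/r_m$. So these terms add up to at most $3t\,\omega(r_m)/r_m\le3\omega(t)$, and \eqref{eq:mod} follows.

Choose a finite set $\mathcal M_\mu\subset\mathcal M\cap[\mu,\infty)$ with $\sum_{\mathcal M_\mu}2^mb_m\ge\mu$. For $m\in\mathcal M_\mu$ let $a_m=2^{-m}b_m\in[K_m^{-2},1]$, and let $\sigma^m$ be the map of Lemma \ref{lem:block} for $K=K_m$. Define
\[
\tau_\mu=\sum_{m\in\mathcal M_\mu}\sqrt{a_m}\,\sigma^m,\qquad\mathcal K_\mu=\bigcup_{m\in\mathcal M_\mu}\{k:K_m<k\le2K_m\}.
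\]
Then (L2.1) follows from (L1.1) and \eqref{eq:schwarz}.

Let $\tau^{<m}$ be the sum of the terms of $\tau_\mu$ with index less than $m$. By (L1.1), $\|\sigma^m\|\le3\Lambda^{K_m}$ and $\|\tau^{<m}\|\le4\Lambda^{K_m/4}$. We have $F_\mu=\sum_mF^m$ and $S_\mu=\sum_mS^m$, where
\[
F^m=\re I\big[a_m\beta(\sigma^m)+2\sqrt{a_m}\,\beta(\sigma^m,\tau^{<m})\big],\qquad S^m=\sqrt{a_m}\,I[\sigma^m].
\]
Apply \eqref{eq:schwarz} to each summand $t_k$ of $\sigma^m$, and use (L1.2) and $b_m\ge1/K_m$. On $\overline\D$ we find
\begin{align*}
|F^m|&\le Ca_m\sqrt{K_m}+C\Lambda^{K_m/4-K_m/2}\le Cb_m,\\
\operatorname{Lip}F^m&\le Ca_m\Lambda^{2K_m}+C\Lambda^{5K_m/4}\le Cb_m/r_m,\\
|S^m|&\le C\Lambda^{-K_m/2}\le C\Lambda^{-K_m/4}\,b_m,\\
\operatorname{Lip}S^m&\le3\Lambda^{K_m}\le C\Lambda^{-K_m/4}\,b_m/r_m .
\end{align*}
By \eqref{eq:mod}, $\|F_\mu\|_{\omega,\overline\D}\le C$ and $\|S_\mu\|_{\omega,\overline\D}\le C\Lambda^{-K_\mu/4}$.

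Now let $m\in\mathcal M_\mu$ and $K_m<k\le2K_m$. On $A_k$, (L1.3) gives
\[
|\sqrt{a_m}\,\sigma^m|\ge\sqrt{a_mn_k}/30\ge\Lambda^{K_m/2}/(30K_m).
\]
The earlier blocks contribute at most $4\Lambda^{K_m/4}$. The later blocks involve only indices $j>2k$, for which $n_j/n_k\ge\sqrt{n_j}$. So they contribute at most $\sum_j2\sqrt{n_j}\,e^{-\sqrt{n_j}/2}\le C$. For large $\mu$ it follows that $\ell_{\mu,k}\ge\sqrt{a_mn_k}/40$. This gives the first limit in (L2.3). The sum in (L2.3) is at least $\sum_mK_ma_m/1600\ge\mu/1600$, which gives the second.
\end{proof}

\section{Main lemma}

The next result says that the intrinsic radius of a bordered minimal surface can be made arbitrarily large by a deformation which is small in the norm $\|\cdot\|_\omega$. For the uniform norm this is \cite[Lemma 4.1]{ADFL}.

\begin{lemma}\label{lem:main}
Assume \eqref{eq:div}. Let $N$ be a compact bordered Riemann surface, $p_0\in\intc N$, and $X:N\to\R^3$ a conformal minimal immersion of class $C^1$. For any $\lambda,\ve>0$ there is a conformal minimal immersion $\widehat X:N\to\R^3$ of class $C^1$ such that
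\begin{enumerate}[\rm({L3}.1)]
\item $\|\widehat X-X\|_{\omega,N}<\ve$.
\item $\dist_{\widehat X}(p_0,\partial N)>\lambda$.
\item $\widehat X$ has the same flux as $X$.
\item $\widehat X$ is injective on $\partial N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two properties are stable under $C^1$-small perturbations, so by (F2) we may ignore (L3.4). Regard $N$ as a domain with analytic boundary in its double. By (F1) we may assume that $X$ is nonflat and is given by \eqref{eq:spin} on a neighborhood of $N$.

Choose disjoint annular neighborhoods $\{\rho<|z|<1/\rho\}$ of the boundary curves, with $\rho>1/2$, in which $z$ is a holomorphic coordinate and $N$ is given by $|z|\le1$. Let $N'$ be the union of $N$ and these annuli. We take it relatively compact in the domain of $X$. In each annulus
\[
\theta=\varphi^2z^{\kappa-1}dz,
\]
where $\varphi$ is holomorphic without zeros and $\kappa\in\{0,1\}$ is determined by the parity of the winding number of $\theta/dz$. In that annulus we use the maps $\tau_\mu,F_\mu,S_\mu$ of Lemma \ref{lem:model} for this value of $\kappa$.

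\smallskip
\noindent\emph{Step 1: gluing.} Fix $\rho<\rho_1<\rho_2<\rho_3<1$ and a smooth function $\chi(|z|)$ equal to $0$ for $|z|\le\rho_1$ and to $1$ for $|z|\ge\rho_2$. Let $T_\mu=\chi\tau_\mu/\varphi$ in the annuli and $T_\mu=0$ elsewhere. The forms $\bar\partial T_\mu$ are supported in the fixed compact set $\{\rho_1\le|z|\le\rho_2\}$, and they tend to $0$ uniformly by (L2.1). Integrating against a Cauchy kernel of the domain of $X$, we obtain maps $w_\mu$ with $\bar\partial w_\mu=\bar\partial T_\mu$ and $w_\mu\to0$ uniformly on $N'$. Then
\[
s_\mu=s+T_\mu-w_\mu
\]
is holomorphic on $N'$, and $s_\mu\to s$ locally uniformly in $\intc N$.

\smallskip
\noindent\emph{Step 2: periods and zeros.} Take smooth loops $C_1,\ldots,C_l\subset\intc N$, meeting only at $p_0$, whose union is a deformation retract of $N'$ (none if $N$ is a disk). For $f\in\mathcal O(N')^2$ let $\mathcal P(f)=\big(\int_{C_j}\beta(f)\theta\big)_j\in\C^{3l}$. We claim that for each $p\in N$ the linear map
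\begin{equation}\label{eq:onto}
\mathcal O(N')^2\ni f\longmapsto\big(d\mathcal P_s(f),f(p)\big)\in\C^{3l}\times\C^2
\end{equation}
is onto. Suppose that
\[
\sum_j\int_{C_j}c_j\cdot\beta(s,f)\,\theta+c_0\cdot f(p)=0
\]
for all such $f$. The compact set $\bigcup C_j\cup\{p\}$ has empty interior, and its complement has no relatively compact component in $N'$. By Bishop's theorem \cite{B}, continuous functions on it are uniform limits of holomorphic functions on $N'$. So the identity holds for all continuous $f$. Hence $c_0=0$, and $c_j\cdot\beta(s,\cdot)=0$ along $C_j$, and therefore on $N'$. Since the values of $s$ span $\C^2$ and those of $\beta$ span $\C^3$, we get $c_j=0$. This proves the claim.

By compactness there is a finite dimensional subspace $V\subset\mathcal O(N')^2$ on which \eqref{eq:onto} is onto for all $p\in N$. The polynomial maps $V\ni v\mapsto\mathcal P(s_\mu+v)$ converge to $v\mapsto\mathcal P(s+v)$. By the implicit function theorem there are $\delta_\mu\to0$ such that, for large $\mu$,
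\[
Z_\mu=\{v\in V:|v|<\delta_\mu,\ \mathcal P(s_\mu+v)=\mathcal P(s)\}
\]
is a nonempty complex manifold. Moreover, $Z_\mu\ni v\mapsto v(p)\in\C^2$ is a submersion for every $p$ in a neighborhood $W$ of $N$. Consequently, the zero set of $(p,v)\mapsto s_\mu(p)+v(p)$ in $W\times Z_\mu$ is empty or a complex manifold of dimension $\dim Z_\mu-1$. Its projection to $Z_\mu$ has measure zero. Choose $v_\mu\in Z_\mu$ outside this projection. Then
\[
Y_\mu(p)=X(p_0)+\re\int_{p_0}^p\beta(s_\mu+v_\mu)\,\theta
\]
is a conformal minimal immersion of $N$ with the flux of $X$. Furthermore, $Y_\mu\to X$ in $C^1$ on compact subsets of $\intc N$.

\smallskip
\noindent\emph{Step 3: the estimates.} In each collar $O=\{\rho_3\le|z|\le1\}$ we have
\[
dY_\mu=\re\big(\beta(y_\mu+\tau_\mu)\,z^{\kappa-1}dz\big),\qquad y_\mu=\varphi\,(s-w_\mu+v_\mu).
\]
The maps $y_\mu$ are holomorphic for $\rho_2<|z|<1/\rho$, so $y_\mu\to\varphi s$ in $C^1(O)$. Since $dS_\mu=\tau_\mu z^{\kappa-1}dz$, the map
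\[
H_\mu=Y_\mu-X-F_\mu-2\re\beta(y_\mu,S_\mu)
\]
satisfies
\[
dH_\mu=\re\Big(\big(\beta(y_\mu)-\beta(\varphi s)\big)z^{\kappa-1}dz-2\beta(dy_\mu,S_\mu)\Big).
\]
By (L2.2) this tends to $0$ uniformly on $O$. Also $H_\mu\to0$ on $\{|z|=\rho_3\}$, so $H_\mu\to0$ in $C^1(O)$. Using (L2.2) again, we get $\|Y_\mu-X\|_{\omega,O}\to0$. The relative interiors of the collars and of a compact subset of $\intc N$ cover $N$. Hence $\|Y_\mu-X\|_{\omega,N}\to0$.

Let $\mu$ be large. The $y_\mu$ are uniformly bounded on $O$, so (L2.3) gives $|y_\mu+\tau_\mu|\ge\ell_{\mu,k}/2$ on $A_k\subset O$ for $k\in\mathcal K_\mu$. A path from $p_0$ to $\partial N$ crosses all these annuli in one of the collars, and $\int|dz|/|z|\ge1/n_k$ along a crossing of $A_k$. By \eqref{eq:spin} its $Y_\mu$-length is at least $\frac18\sum_{\mathcal K_\mu}\ell_{\mu,k}^2/n_k$, which tends to infinity. Thus $\widehat X=Y_\mu$ works for large $\mu$.
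\end{proof}

\section{Compact complete minimal immersions with a given modulus}

The existence part of the first theorem in the introduction is contained in the following one. An initial map $X$ always exists, since $N_{j_0}$ admits a holomorphic immersion in $\C\subset\R^3$.

\begin{theorem}\label{th:exist}
Let $M$ be a domain with disk ends, $\omega$ a modulus of continuity satisfying \eqref{eq:div}, and $h$ a gauge with $\liminf_{t\to0}h(t)/t=0$. Let $j_0\in\N$ and let $X:N_{j_0}\to\R^3$ be a conformal minimal immersion of class $C^1$. For every $\ve>0$ there is a continuous map $Y:\overline M\to\R^3$ such that
\begin{enumerate}[\rm(I)]
\item $\|Y-X\|_{\omega,\overline M}<\ve$. In particular $\|Y\|_{\omega,\overline M}<\infty$.
\item $Y_{|M}$ is a complete conformal minimal immersion with the flux of $X_{|M}$.
\item $Y_{|\partial M}$ is an embedding, so the $Y(\partial D_i)$ are disjoint Jordan curves.
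\item $\Hs^h(Y(\partial M))=0$, and $Y(\partial M)$ has Hausdorff dimension $1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{th:exist}}

Fix $p_0\in M$, and put $X_{j_0}=X$ and $\ve_{j_0}=\ve/2$. For $j>j_0$ let $X_j:N_j\to\R^3$ be given by Lemma \ref{lem:main}, applied to $(X_{j-1})_{|N_j}$ with $\lambda=j$ and tolerance $\ve_{j-1}$. Then choose $0<\ve_j<\ve_{j-1}/2$ so small that the following hold.
\begin{enumerate}[\rm(A$_j$)]
\item Every harmonic map $M\to\R^3$ uniformly within $2\ve_j$ of $X_j$ is an immersion on $\{p\in M:\dist(p,\partial M)\ge1/j\}$.
\item $|X_j(p)-X_j(q)|>4\ve_j$ whenever $p,q\in\partial N_j$ and $\dist(p,q)\ge1/j$.
\item $16\ve_j<\delta_j$, where $\delta_j\in(0,1)$ is such that $|X_j(p)-X_j(q)|\ge\delta_j/2$ whenever $\dist_{X_j}(p,q)=\delta_j$.
\item $2\ve_j<r_j$, where $r_j<1/j$ is such that $X_j(\partial N_j)$ is covered by $m_j$ balls of radius $r_j$ with $m_jh(4r_j)<1/j$. We require the same, with another radius, for the gauge $h_0(t)=t/\log(e+1/t)$.
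\end{enumerate}
The number $\delta_j$ exists because $X_j$ is a $C^1$ immersion of a compact surface. The number $r_j$ exists because $X_j(\partial N_j)$ consists of finitely many curves of finite length, and so is covered by $O(1/r)$ balls of radius $r$.

The maps $X_j$ converge on $\overline M$ to a map $Y$ with $\|Y-X_j\|_{\omega,\overline M}<2\ve_j$ for all $j\ge j_0$. We check the conclusions.

\noindent$\bullet$ Statement (I) is the case $j=j_0$.

\noindent$\bullet$ By (A$_j$) and (L3.3), $Y_{|M}$ is a conformal minimal immersion with the required flux. Let $\gamma$ be a divergent path in $M$ starting at $p_0$. It has a cluster point on some $\partial D_i$. For every large $j$ it therefore contains points at $X_j$-distance greater than $j$ from $p_0$. So it passes successively through points $p_0,p_1,\ldots,p_L$ with $\dist_{X_j}(p_{l-1},p_l)=\delta_j$ and $(L+1)\delta_j>j$. By (C$_j$), $|Y(p_l)-Y(p_{l-1})|\ge\delta_j/4$. Hence $Y\circ\gamma$ has length at least $(j-1)/4$ for all large $j$. This proves (II).

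\noindent$\bullet$ Two distinct points of $\partial M$ lie in $\partial N_j$, at distance at least $1/j$, when $j$ is large. By (B$_j$) their images under $Y$ differ. Since $\partial M$ is compact, (III) follows.

\noindent$\bullet$ By (D$_j$), for large $j$ the curve $Y(\partial D_i)$ is covered by $m_j$ sets of diameter at most $4r_j$. So it is $\Hs^h$-null, and so is $Y(\partial M)$. In the same way $Y(\partial M)$ is $\Hs^{h_0}$-null, so its dimension is at most $1$. It contains a Jordan curve, and (IV) follows. \qed

\subsection{Sharpness of the modulus}

The converse uses only harmonicity.

\begin{theorem}\label{th:nec}
Let $M$ be a domain with disk ends, and assume that the integral in \eqref{eq:div} converges. If $X:\overline M\to\R^n$ is harmonic in $M$ and $\|X\|_{\omega,\overline M}<\infty$, then $X$ maps some divergent path in $M$ to a path of finite length.
\end{theorem}

\begin{proof}
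Take a disk $D_i$ isolated from the others, and a collar $\{\rho<|z|\le1\}$ of $\partial D_i$ in $\overline M$ whose conformal coordinate is smooth up to the boundary. Let $U=\sum c_kr^{|k|}e^{{\rm i}k\vartheta}$ be the Poisson integral of $X_{|\T}$. By reflection, $X-U$ has bounded gradient near $\T$. So it suffices to show that $U$ maps almost every radius to a path of finite length. Below, $C$ may depend on $X$.

Parseval's identity gives $\sum|c_k|^2|e^{{\rm i}ku}-1|^2\le C\omega(u)^2$. Averaging over $u\in[0,t]$, we get
\[
\sum_k|c_k|^2\min\{1,k^2t^2\}\le C\omega(t)^2 .
\]
Let $\phi(r)^2=\sum k^2|c_k|^2r^{2|k|-2}$, the mean of $|\partial_rU|^2$ on the circle $|z|=r$. Since $\int_{1-t}^1k^2r^{2|k|-2}(1-r)\,dr\le\min\{1,k^2t^2\}$, we have
\[
\int_{1-t}^1\phi(r)^2(1-r)\,dr\le C\omega(t)^2 .
\]
Put $t_m=\exp(-2^m)$. By the Cauchy--Schwarz inequality,
\[
\int_{1-t_m}^{1-t_{m+1}}\phi(r)\,dr\le C\,2^{m/2}\omega(t_m)\le C\int_{t_m}^{t_{m-1}}\frac{\omega(t)}{t\sqrt{\log(1/t)}}\,dt .
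\]
Hence $\int_0^1\phi\,dr<\infty$, and $\int_0^1|\partial_rU|\,dr<\infty$ for almost every $\vartheta$.
\end{proof}

Theorems \ref{th:exist} and \ref{th:nec} together prove the first theorem in the introduction.

\section{The size of the limit set}

Let $X:M\to\R^n$ be a complete minimal immersion of an open surface, of any genus. An \emph{isolated end} of $M$ is represented by a closed connected subsurface $\Sigma$ with compact boundary and exactly one end. Its \emph{limit set} $\G\subset\R^n$ consists of the limits of $X(p_j)$ along divergent sequences $p_j\in\Sigma$. We shall often use that
\begin{equation}\label{eq:proper}
\Sigma\cap X^{-1}(A)\text{ is compact if $A$ is compact and }A\cap\G=\emptyset .
\end{equation}

\begin{theorem}\label{th:sigma}
No nonempty relatively open subset of $\G$ has $\sigma$-finite length.
\end{theorem}

The limit set taken in $\R^n\cup\{\infty\}$ is a decreasing intersection of continua, hence a continuum. Unless it is a single point, there is $r_0>0$ with the following property:
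\begin{equation}\label{eq:cont}
\begin{gathered}
\text{for all $y\in\G$ and $r<r_0$, the set $\G\cap\overline\B(y,r)$}\\
\text{contains a continuum of diameter at least $r$.}
\end{gathered}
\end{equation}

\subsection{Tangent points}

A line $L$ through $x\in\G$ is \emph{tangent} to $\G$ at $x$ if $\dist(y,L)=o(|y-x|)$ as $y\to x$ in $\G$. For simple curves the next lemma is due to Cs\"ornyei and Wilson \cite{CW}. We use three standard results from \cite[Chapters 6, 15 and 18]{M}.
\begin{enumerate}[\rm(G1)]
\item If a finite Borel measure $\mathfrak m$ vanishes on a compact set $F$, then $\mathfrak m(\B(x,r))=o(r)$ for $\Hs^1$-almost all $x\in F$.
\item A purely unrectifiable Borel set of finite length has null projection on almost every line (Besicovitch--Federer).
\item A Borel set of finite length has an approximate tangent line at almost every point of its rectifiable part.
\end{enumerate}

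\begin{lemma}\label{lem:tangent}
Let $\G\subset\R^n$ be a closed set satisfying \eqref{eq:cont}. If a nonempty relatively open subset of $\G$ has $\sigma$-finite length, then the set of points where $\G$ has a tangent line is not $\Hs^1$-null.
\end{lemma}

\begin{proof}
In a family of concentric spheres, all but countably many meet a set of $\sigma$-finite length in a null set. So there is a closed ball $B_0$, centered on $\G$ and of radius $r<r_0$, such that $G=\G\cap B_0$ has $\sigma$-finite length and $G\cap\partial B_0$ is null. For the same reason, we can and do choose all covering balls below with boundaries meeting $G$ in null sets.

By inner regularity, $G=Z\cup\bigcup_kG_k$, where $Z\supset G\cap\partial B_0$ is null and the $G_k$ are compact of finite length. Cover $Z$ by open balls with sum of diameters less than $r/2$, and let $F_0$ be the part of $G$ outside them. It is compact, and it has positive length by \eqref{eq:cont}. Let $F$ be the support of the restriction of $\Hs^1$ to $F_0$. The set $F_0\setminus F$ is null, so it can be covered by open balls disjoint from $F$ with finite sum of diameters. Denote all the balls of both covers by $U_j$ and their diameters by $d_j$. Then $\sum d_j<\infty$ and $G\setminus F=G\cap\bigcup U_j$.

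Since $F\subset\bigcup G_k$, Baire's theorem gives an open ball $B\subset B_0$ which meets $F$ and satisfies $F\cap B\subset G_k$ for some $k$. Thus $F_1=F\cap B$ satisfies
\[
0<\Hs^1(F_1)<\infty,\qquad\G\cap B\subset F_1\cup\bigcup_jU_j .
\]
Let $\mathfrak m$ be the measure with mass $d_j$ at the center of $U_j$. By (G1), almost every $x\in F_1$ lies in no $\overline{U_j}$ and satisfies $\mathfrak m(\B(x,r))=o(r)$. For such $x$, the diameters of the $U_j$ meeting $\B(x,r)$ tend to $0$ uniformly as $r\to0$. They also satisfy $d_j\le\mathfrak m(\B(x,r+d_j))$, so $d_j\le r$ when $r$ is small. Therefore
\begin{equation}\label{eq:dust}
\sum\{d_j:U_j\cap\B(x,r)\ne\emptyset\}\le\mathfrak m(\B(x,2r))=o(r).
\end{equation}

For small $r$, the continuum given by \eqref{eq:cont} at $x$ has projections of length at least $r/2$ on an open set of lines. By \eqref{eq:dust}, the projections of $F_1$ on these lines have positive length. By (G2) and (G3), there is a set of points $x\in F_1$, of positive length, at which \eqref{eq:dust} holds and $F_1$ has an approximate tangent line $L$.

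We show that $L$ is tangent to $\G$ at $x$. Let $0<\eta<1$, and suppose that $y\in\G$ has $r=|y-x|$ small and $\dist(y,L)>\eta r$. The ball $\overline\B(y,\eta r/2)$ lies in $\B(x,2r)$ and outside the cone $\{\dist(\cdot,L)\le\eta|\cdot-x|/4\}$. So it meets $F_1$ in length $o(r)$, and the $U_j$ meeting it have total diameter $o(r)$. But it contains a continuum in $\G$ of diameter at least $\eta r/2$. This is impossible for small $r$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sigma}}

Suppose that the theorem fails. Fix a smooth function $\chi:\Sigma\to[0,1]$ which vanishes near $\partial\Sigma$ and equals $1$ outside a compact set. From now on all preimages are taken in $\Sigma$, and $\Delta$ and $dA$ refer to the induced metric.

Assume first that $X$ has a finite limit at the end, say $0$. For $\ve>0$ the function $u=(|X|^2-\ve)_+$ is subharmonic with compact support, and $\Delta u=4$ where $u>0$. Hence
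\[
4\int_{\{u>0\}}\chi\,dA\le\int u\,\Delta\chi\,dA\le\int|X|^2|\Delta\chi|\,dA<\infty .
\]
Letting $\ve\to0$ shows that $\Sigma$ has finite area. This contradicts (F3), because $\Sigma$ contains infinitely many disjoint intrinsic unit balls.

So \eqref{eq:cont} holds and Lemma \ref{lem:tangent} applies. Consider a countable dense set of axes and a countable set of radii. For one such axis and radius, the closed set of points at which $\G$ lies, within that radius, in the double cone of slope $1/8$ around that axis has positive length. Thus, in suitable orthonormal coordinates $x=(x',x_n)$, there are $\rho\in(0,1)$ and a compact set $E\subset\G\cap\overline\B(0,\rho/10)$ of positive length with
\begin{equation}\label{eq:cone}
|x'-q'|\le\tfrac18|x_n-q_n|\qquad\text{for all }q\in E,\ x\in\G\cap\overline\B(0,2\rho).
\end{equation}
The coordinate $x_n$ is bi-Lipschitz on $E$. So $E=\{q(t):t\in T\}$, where $q(t)_n=t$ and $T\subset\R$ is compact of positive measure. Define
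\[
Q(x)=|x'|^2-\tfrac1{16}x_n^2,\qquad\widetilde Q(x)=|x'|^2-\tfrac14x_n^2,\qquad\Phi(x)=\max_{q\in E}Q(x-q).
\]
Since $X$ is harmonic, $\sum_i|\nabla X_i|^2=2$ and $|\nabla X_n|\le1$, we have
\begin{equation}\label{eq:sub}
\Delta Q(X-q)\ge1,\qquad\Delta\widetilde Q(X-q)\ge1 .
\end{equation}
By \eqref{eq:cone}, $\Phi=0$ on $E$ and $\Phi<0$ on the rest of $\G\cap\overline\B(0,2\rho)$.

\smallskip
\noindent\emph{Step 1: the preimage of $\Omega=\{\Phi>0\}\cap\B(0,3\rho/2)$ has finite area.}
Take a smooth $\psi\ge0$ supported in $\B(0,2\rho)$ and equal to $1$ on $\B(0,3\rho/2)$. Put $\phi=\chi\cdot(\psi\circ X)$ and $u=(\Phi\circ X-\ve)_+$. By \eqref{eq:sub}, the continuous function $u$ is subharmonic, and $\Delta u\ge1$ as distributions on $\{u>0\}$. By \eqref{eq:proper}, $\supp u\cap\supp\phi$ is compact. Hence
\[
\int_{\{u>0\}}\phi\,dA\le\int u\,\Delta\phi\,dA\le\int(\Phi\circ X)_+\,|\Delta\phi|\,dA .
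\]
Outside a compact set, $\Delta\phi$ is supported where $3\rho/2\le|X|\le2\rho$. The set $\{\Phi\ge0,\ 3\rho/2\le|x|\le2\rho\}$ misses $\G$, so the last integrand has compact support. Letting $\ve\to0$ proves the assertion.

\smallskip
\noindent\emph{Step 2: a weighted estimate.}
For $q\in E$ let
\[
C_q=\{x\in\B(0,3\rho/2):|x_n-q_n|<4|x'-q'|\}\subset\Omega,\qquad W(q)=\int_{X^{-1}(C_q)}\frac{dA}{|X-q|}.
\]
We claim that $W(q(t))<\infty$ for almost every $t\in T$. If $x\in C_q\cap C_p$, then \eqref{eq:cone} gives
\[
|q'-p'|\le\tfrac18|q_n-p_n|\le\tfrac12\big(|x'-q'|+|x'-p'|\big).
\]
So $|x'-q'|$ lies between $d/3$ and $3d$, where $d=|x'-p'|$, and $|q_n-x_n|<12d$. Consequently, for every $x$,
\[
\int_{\{t\in T\,:\,x\in C_{q(t)}\}}\frac{dt}{|x-q(t)|}\le24d\cdot\frac3d=72 .
\]
The claim follows from Fubini's theorem and Step 1.

\smallskip
\noindent\emph{Step 3: if $W(q)<\infty$, then $Z_q=\{|X|\le\rho,\ \widetilde Q(X-q)\ge0\}\subset\Sigma$ is compact.}
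The set $\partial\Sigma\cup(Z_q\cap\{|X|=\rho\})$ is compact by \eqref{eq:proper} and \eqref{eq:cone}. Let $K$ be its closed intrinsic $1$-neighborhood in $M$, which is compact by completeness. Since $Z_q$ is closed, it suffices to bound $\dist_X(p,K)$ for $p\in Z_q\setminus K$. By \eqref{eq:sub}, $\widetilde Q(X-q)$ has no interior local maximum. So by density we may assume $c=\widetilde Q(X(p)-q)>0$.

Let $V$ be the component containing $p$ of the open set
\[
\{y\in\intc\Sigma:|X(y)|<\rho,\ \widetilde Q(X(y)-q)>c/2\}.
\]
By \eqref{eq:proper} and \eqref{eq:cone}, $\overline V$ is compact. The maximum of $\widetilde Q(X-q)$ on $\overline V$ is at least $c$ and is attained on $\partial V$, hence at a point of $\partial\Sigma$ or of $Z_q\cap\{|X|=\rho\}$. Thus there is a path $\gamma\subset V$ from $p$ to $K$. We stop it when it first meets $K$.

For $y\in\gamma$ let $D(y)$ be the intrinsic ball with center $y$ and radius $r(y)=|X(y)-q|/100\in(0,1)$. It lies in $\Sigma$. The point $x=X(y)$ satisfies $|x_n-q_n|\le2|x'-q'|$, so $r(y)\le0.03\,|x'-q'|$ and $X(D(y))\subset C_q$. Also $|X-q|\le101\,r(y)$ on $D(y)$. By (F3),
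\[
\int_{D(y)}\frac{dA}{|X-q|}\ge\frac{\pi\,r(y)}{101}.
\]
Choose finitely many disjoint balls $D(y_j)$ whose triples cover $\gamma$. Since $\gamma$ is connected,
\[
\dist_X(p,K)\le6\sum_jr(y_j)\le\frac{606}{\pi}\,W(q),
\]
as required.

\smallskip
\noindent\emph{Step 4: conclusion.}
By Step 2 we can choose $t_1<t_2<t_3<t_4$ in $T$ with $W(q(t_1))$ and $W(q(t_3))$ finite. Let $R=\{|x|<\rho,\ t_1<x_n<t_3\}$. The spherical part of $\partial R$ misses $\G$ by \eqref{eq:cone}. The preimages of the two flat parts lie in $Z_{q(t_1)}$ and $Z_{q(t_3)}$. So $X^{-1}(\partial R)$ is compact, and some connected neighborhood $U$ of the end avoids it. Since $q(t_2)\in\G\cap R$, the connected set $X(U)$ lies in $R$. Hence $\G\subset\overline R$. But $q(t_4)\in\G\setminus\overline R$, a contradiction. \qed

\subsection{Some consequences}

A domain with disk ends has an isolated end. For a compact immersion $X$, the limit set of that end is a nonempty subset of $X(\partial M)$. Moreover, $\Hs^h$ dominates a positive multiple of $\Hs^1$ when $\liminf_{t\to0}h(t)/t>0$. So Theorems \ref{th:exist} and \ref{th:sigma} give the following dichotomy.

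\begin{corollary}
Let $M$ be a domain with disk ends and $h$ a gauge. If $\liminf_{t\to0}h(t)/t=0$, then $\Hs^h(X(\partial M))=0$ for some compact complete conformal minimal immersion $X:M\to\R^3$. Otherwise, $X(\partial M)$ has non-$\sigma$-finite $\Hs^h$ measure for every such immersion.
\end{corollary}

Finally, we recover the density theorem of \cite{A} with optimal boundary behavior.

\begin{corollary}
Let $N$ be a compact bordered Riemann surface and $X:N\to\R^3$ a continuous map which is a conformal minimal immersion in $\intc N$. Let $\omega$ and $h$ be as in Theorem \ref{th:exist}. Then $X(N)$ and $X(\partial N)$ can be simultaneously approximated, in the Hausdorff distance, by $Y(\overline M)$ and $Y(\partial M)$, where $M$ is homeomorphic to $\intc N$, $Y_{|M}$ is a complete conformal minimal immersion, $\|Y\|_{\omega,\overline M}<\infty$, and {\rm(III)} and {\rm(IV)} hold.
\end{corollary}

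\begin{proof}
Remove thin collars from $N$ and cap the boundary curves with disks. Then apply Theorem \ref{th:exist} to the restriction of $X$.
\end{proof}

\end{document}
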